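# Exact two-body encoding of many-body spin interactions for quantum simulation with polar molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every finite-range spin Hamiltonian in one, two or three dimensions is reproduced without error by two-body interactions of bounded strength between neighboring multilevel particles. The equivalence covers the dynamics, the ground states and the gap, and it needs neither commuting terms nor perturbation theory. Polar molecules under fast local control can therefore simulate any such model in a dipolar interaction time that is linear in the simulated time and independent of system size and accuracy. For the toric code in an arbitrary magnetic field, eight storage states per molecule suffice.

## I. Introduction

Many of the models that motivate quantum simulation [1], such as lattice gauge theories and Kitaev's toric code [2], couple three or more spins at once. Laboratory forces act between pairs of particles. A simulator has to convert one kind of interaction into the other, and the cost of this conversion limits the energy scale that it can reach.

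Polar molecules offer long-lived internal states and strong dipolar forces, but their many-body couplings are weak when generated perturbatively [3]. Weimer avoided perturbation theory with a digital architecture in which gates map each many-body term onto a control molecule [4], following a proposal for Rydberg atoms [5]. This works well for commuting terms (see also Ref. [6]). Noncommuting terms require small time steps, and each step costs a fixed number of entangling gates, so the simulation slows down without bound as the accuracy increases. Shorter pulse sequences reduce this divergence without removing it [7]. For $N$ spins, time $t$ and error $\varepsilon$, the circuit depth $t\,\mathrm{polylog}(Nt/\varepsilon)$ of Ref. [8] has recently been lowered to $O(t\log(Nt/\varepsilon))$ [9], and a further reduction has been announced [10]. However, no circuit depth can be independent of $N$ [9].

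Static constructions meet a similar obstacle. Perturbative gadgets need couplings that grow polynomially with $N$ and $1/\varepsilon$ [11], unless an extensive energy error is accepted [12]. Harley and Christandl reduced this growth to a polylogarithm for properties of noncritical ground and thermal states, using classical extrapolation [13]. Strong couplings are unavoidable for gadgets whose encoding is close to the identity [14], and a two-body construction based on subsystem codes also needs a large penalty [15]. Exact reductions are known for special cases: classical models [16], the toric code and quantum doubles [17], and models with few many-body terms [18]. Grouping spins into larger particles is not enough, because bounded cells necessarily meet in threes in the plane and in fours in space.

In this article, we give an exact reduction with bounded couplings for all finite-range models in up to three dimensions. The idea is to store the spins near a meeting point of cells in a code, so that different pairs of molecules can act on the same spin. We draw on quantum secret sharing [19], the Bacon–Shor code [20] and instantaneous nonlocal computation [21]. To our knowledge, their use for this purpose and the resulting reduction are new. We first specify the setup and construct the gates and codes needed for a single interaction. We then assemble the full lattice model, treat the toric code explicitly, and discuss imperfections and experimental requirements.

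## II. Setup of the system

We consider molecules pinned to a square or cubic optical lattice and set $\hbar=1$. As in Ref. [4], information is stored in noninteracting nuclear spin states, and microwave pulses transfer population to a dressed rotational manifold with an effective dipole moment. We use $2^\nu$ storage states, so that each molecule holds $\nu$ qubits [22], and we assume that each storage state has a partner in the dressed manifold. With $n_u$ the projector onto this manifold for molecule $u$, the interaction is

$$H_{dd}=\sum_{u<v}V_{uv}\,n_un_v. \tag{1}$$

The full $1/r^3$ tail is included, and $V_{dd}$ denotes the nearest-neighbor scale. In three dimensions we take the quantization axis along $(1,1,0)$, so that the coupling is nonzero along every direction in $\{0,1\}^3$.

We allow arbitrary single-molecule pulses and treat them as instantaneous. The cost of a protocol is the total time $T$ spent evolving under $H_{dd}$. This is the standard measure when local control is fast [7,23]. We return to the pulse duration in Sec. IV.

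## III. Simulation of finite-range spin models

Let

$$H=\sum_\ell h_\ell \tag{2}$$

act on $N$ spins $1/2$ in $\mathbb Z^d$, with $d\le3$. Each term has a support of diameter at most $R$ in the maximum norm, and the norms of the terms acting on any one spin add up to at most $E$. The ground state energy is $E_{\rm gs}$. We make no other assumption about $H$.

We will construct an isometry $W$ from the spins into $O(N)$ molecules. It is a tensor product of codes, each involving at most four molecules, and it depends only on the supports of the terms. With $\nu$ and a constant $C$ that depend only on $R$, the following statements hold.

**(i) Dynamics.** There is a two-body Hamiltonian $\tilde H$ between neighboring molecules, of strength at most $CE$ per molecule, such that

$$\tilde HW=WH,\qquad\text{and hence}\qquad e^{-i\tilde Ht}W=We^{-iHt}\ \text{ for all } t. \tag{3}$$

**(ii) Low-energy spectrum.** There is a two-body Hamiltonian $K$ between neighboring molecules, of strength at most $C$ per molecule, with $KW=0$. For every $\Delta>0$, the spectrum of $\tilde H+(\Delta+CE)K$ below $E_{\rm gs}+\Delta$ coincides with that of $H$, including multiplicities. The corresponding eigenstates are the images under $W$ of those of $H$.

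**(iii) Simulation time.** For every $t\ge0$ and $\varepsilon>0$, a pulse sequence implements $e^{-iHt}$ with operator norm error at most $\varepsilon$ and interaction time

$$T\le C\,(Et+1)/V_{dd}, \tag{4}$$

including encoding and decoding.

We say that $\tilde O$ *represents* $O$ if $\tilde OW=WO$. We say that a pair of molecules has *access* to a set of spins if every operator on these spins is represented on that pair, by a map that preserves sums, products and adjoints. Such maps and their tensor products do not increase norms.

### A. Single interactions

#### 1. Pair gates without crosstalk

Take disjoint pairs of molecules $(u_m,v_m)$ and a Pauli string $Q_u$ on each molecule. We wish to apply $\exp(-i\sum_m\theta_mQ_{u_m}Q_{v_m})$. Changing the sign of one string if necessary, we may assume that $t_m=4\theta_m/V_{u_mv_m}\ge0$.

If the $+1$ eigenspace of $\pm Q_u$ is temporarily transferred to the dressed manifold, then $n_u$ acts as $(1\pm Q_u)/2$. Following the refocusing method of Ref. [24], we assign to each pair a different row $w_{mk}=\pm1$ of a Hadamard matrix of order $M$ and use $M$ time slots. In slot $k$, both molecules of pair $m$ are transferred with the sign $w_{mk}$ for a time $t_m/M$, starting at the beginning of the slot.

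All terms commute, and the single-molecule terms can be undone by pulses. Two molecules $u,v$ in pairs $m,m'$ acquire the angle

$$\frac{V_{uv}}{4M}\min(t_m,t_{m'})\sum_{k=1}^M w_{mk}w_{m'k}=\theta_m\delta_{mm'}. \tag{5}$$

The dipolar tail therefore cancels exactly. The interaction time is $\max_mt_m$, which is *linear* in the angles. A controlled phase gate takes $t_\pi=\pi/V_{dd}$, as in Ref. [4].

#### 2. A spin shared by three molecules

Let $e_1,e_2,e_3$ be the three pairs that can be formed from three molecules. We want each pair to have access to the same spin. To this end, we take nine qubits $(i,j)$ and place qubit $(i,j)$ in a molecule belonging to $e_i\cap e_j$. The Bacon–Shor operators [20]

$$\bar X_i=\prod_jX_{ij},\qquad \bar Z_i=\prod_jZ_{ji} \tag{6}$$

anticommute, and both act within $e_i$. All six operators commute with the compass Hamiltonian

$$K_0=-\sum_j\sum_{i<i'}X_{ij}X_{i'j}-\sum_i\sum_{j<j'}Z_{ij}Z_{ij'}. \tag{7}$$

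Commuting penalties of this kind have been used for error suppression [25].

The ground space of $K_0$ is the desired code, by the following standard argument. In the $Z$ basis, $K_0$ has nonpositive off-diagonal elements, and it connects all basis states with the same values of $\bar Z_1,\bar Z_2,\bar Z_3$. By the Perron–Frobenius theorem, each such sector has a unique lowest state, whose amplitudes are positive. The operator $\bar X_i\bar X_{i'}$ permutes the basis states of a sector and commutes with $K_0$, so it fixes this state. Hence $\bar X_1=\bar X_2=\bar X_3$ on the ground space. Exchanging $X$ with $Z$ and rows with columns shows that also $\bar Z_1=\bar Z_2=\bar Z_3$.

The ground space is thus spanned by the lowest states of two sectors, which $\bar X_1$ interchanges. It encodes one spin, to which $e_i$ has access through $X\mapsto\bar X_i$ and $Z\mapsto\bar Z_i$.

#### 3. A core shared by four molecules

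This code is needed only for $d=3$. Four molecules $\mathsf A,\mathsf B,\mathsf C,\mathsf D$ form three couples of disjoint pairs,

$$e_{1\pm}=\mathsf{AB},\mathsf{CD};\qquad e_{2\pm}=\mathsf{AC},\mathsf{BD};\qquad e_{3\pm}=\mathsf{AD},\mathsf{BC}. \tag{8}$$

Disjoint pairs cannot both have access to the same spin, since their operators commute. We will instead represent a term by a sum of two pair operators.

Consider a finite set of spins, called a *core*, each carrying three real coordinates $x_1,x_2,x_3$. We construct a code with three properties.

(a) The pair $e_{i\pm}$ has access to the spins with $\pm x_i>1/8$.

(b) Let $h$ be an operator on whose support $x_1$ and $x_2$ each vary by less than $1/4$. Then $h$ is represented by a sum of two pair operators of total norm at most $7\|h\|$, and these are Hermitian if $h$ is.

(c) The code is the ground space of a two-body Hamiltonian.

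*Two layouts.* We add a flag qubit $f$ and define two isometries that distribute the spins among storage slots. Unused slots hold $|0\rangle$.

The first isometry, $L_1$, is controlled by the eigenvalue $s=\pm1$ of $Z_f$. It gives the spins with $x_1>s/8$ to the party $\mathsf{AB}$ and the others to the party $\mathsf{CD}$. Each party also receives a copy of $s$.

The second isometry, $L_2$, is controlled by the eigenvalue $s'$ of $X_f$. A spin with $x_2>s'/8$ goes to $\mathsf A$ if $x_3>0$ and to $\mathsf C$ otherwise. A spin with $x_2\le s'/8$ goes to $\mathsf D$ if $x_3>0$ and to $\mathsf B$ otherwise. Each molecule receives a copy of $s'$.

Both maps consist of Hadamard, NOT, CNOT and controlled swap gates on ancillas in $|0\rangle$. After padding the first layout with such ancillas, we therefore have $UL_1=L_2$ for a circuit $U$ made of Clifford gates and gates $\sqrt S$, where $S=\mathrm{diag}(1,i)$.

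*Realizing both layouts at once.* Speelman showed that two parties sharing finitely many Bell pairs can apply such a circuit without communicating, up to corrections determined by their measurement records $\alpha$ and $\beta$ [21]. We give a variant that also tolerates an error on one Bell pair, which we need for (c).

To send a qubit, the sender encodes it in the five-qubit code [26] and teleports the five qubits, keeping the outcomes. The receiver undoes the Clifford encoding circuit and measures the syndrome. Together, the two records identify a Pauli error on any one of the five Bell pairs. The qubit therefore arrives up to a Pauli operator that is a fixed function of the records.

First, $\mathsf{AB}$ sends its input to $\mathsf{CD}$, which runs the circuit. We maintain the invariant that $\mathsf{CD}$ holds the correct state up to a Pauli string determined by the records. Clifford gates preserve this invariant. Since $\sqrt S X\propto SX\sqrt S$, a gate $\sqrt S$ leaves an unwanted factor $S^{y(\alpha,\beta)}$ on one qubit. Here $y\in\{0,1\}$ is a known function of the records obtained before that gate.

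To remove this factor, the parties perform one round for each possible value $\alpha_0$ of $\alpha$. In this round, $\mathsf{CD}$ sends the affected qubit if $y(\alpha_0,\beta)=1$, and a dummy qubit otherwise. Then $\mathsf{AB}$ applies $S^{-1}$ if $\alpha=\alpha_0$ and sends the qubit back. In total, the affected qubit receives $S^{-y(\alpha,\beta)}$, interspersed with Pauli operators determined by the records. As $S$ is a Clifford gate, the invariant is restored. At the end of the circuit, $\mathsf{CD}$ sends the outputs belonging to $\mathsf A$ and $\mathsf B$.

Each party consults only its own record. If the measurements are performed coherently, with the outcomes copied into both molecules of the party, the protocol is a product of isometries $G_{\mathsf{AB}}\otimes G_{\mathsf{CD}}$. Let $\Phi$ be a state of the Bell pairs and of an idle register, formed as a superposition of states in which at most one Bell pair is faulty. By linearity, for every input $\psi$,

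$$G\psi:=(G_{\mathsf{AB}}\otimes G_{\mathsf{CD}})(\psi\otimes\Phi)=\sum_{\alpha,\beta}|\alpha\rangle_{\mathsf A}|\alpha\rangle_{\mathsf B}|\beta\rangle_{\mathsf C}|\beta\rangle_{\mathsf D}\otimes\xi_{\alpha\beta}\otimes P_{\alpha\beta}U\psi. \tag{9}$$

The $P_{\alpha\beta}$ are Pauli strings, and the unnormalized vectors $\xi_{\alpha\beta}$ of the remaining registers do not depend on $\psi$.

The first form of Eq. (9) shows that an operator $O$ on the input of $\mathsf{AB}$ is represented by $G_{\mathsf{AB}}OG_{\mathsf{AB}}^\dagger$, and likewise for $\mathsf{CD}$. Each of the other four pairs holds both records. By the second form, an operator $O$ on the output slots of such a pair is represented on that pair by

$$\sum_{\alpha,\beta}|\alpha\rangle\langle\alpha|\otimes|\beta\rangle\langle\beta|\otimes P_{\alpha\beta}OP_{\alpha\beta}^\dagger. \tag{10}$$

Thus $\mathsf{AB}$ and $\mathsf{CD}$ can act on the first layout, and the other four pairs can act on the second.

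*The code.* We fix the flag in the state $\chi$ with $(Z_f+X_f)\chi=\sqrt2\,\chi$ and encode a state $\psi$ of the core as $GL_1(\psi\otimes\chi)$. Property (a) follows from the layouts: the spins in question belong to $e_{i\pm}$ for both values of the relevant flag variable, and the pair holds a copy of that variable.

For (b), at most one of the two walls $x_1=\pm1/8$ cuts the support of $h$. There is therefore a sign $s$ for which the whole support belongs to one party in branch $s$ of the first layout. This party can represent $h\otimes(Z_f+s)$, which vanishes in the other branch. In the same way, there is a sign $s'$ for which $\mathsf{AC}$ or $\mathsf{BD}$ can represent $h\otimes(X_f+s')$. Now

$$\frac{h\otimes(Z_f+s)+h\otimes(X_f+s')}{\sqrt2+s+s'}\,(\psi\otimes\chi)=h\psi\otimes\chi. \tag{11}$$

The denominator never vanishes, and the total norm is at most $4\|h\|/(2-\sqrt2)<7\|h\|$. This proves (b). Each summand disturbs the flag, but the two disturbances cancel exactly.

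*The parent Hamiltonian.* For (c), we choose $\Phi$ to be a history state [27]. Let the protocol use $B$ Bell pairs. We add a messenger that resides in $\mathsf A$ or $\mathsf C$ and carries a label $k\in\{0,\dots,B\}$ and one qubit. Let $\Sigma_k$ swap this qubit with the half of Bell pair $k$ held by $\mathsf{AB}$. Consider the positive terms that enforce the following conditions.

1. On $\mathsf{AC}$: there is exactly one messenger, in the symmetric superposition of its two positions. The state then has the form $\sum_k(|k\rangle_{\mathsf A}+|k\rangle_{\mathsf C})\,\phi_k$.
2. On $\mathsf A$: for $k=0$, the messenger qubit is in $|0\rangle$.
3. On $\mathsf{AB}$: $\phi_k=\Sigma_k\phi_0$ for $k\ge1$. The term is $(|k\rangle-|0\rangle\Sigma_k)(\langle k|-\langle0|\Sigma_k)$.
4. On $\mathsf{CD}$: for $k\ge1$, the messenger qubit forms a Bell state with the other half of pair $k$.

Conditions 3 and 4 force every pair to be a Bell state in $\phi_0$. The zero-energy state $\Phi$ is therefore unique, and in each of its branches at most one Bell pair is disturbed, as Eq. (9) requires.

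We conjugate terms 3 and 4 with $G_{\mathsf{AB}}$ and $G_{\mathsf{CD}}$, respectively, and add $1-G_{\mathsf{AB}}G_{\mathsf{AB}}^\dagger$ and $1-G_{\mathsf{CD}}G_{\mathsf{CD}}^\dagger$. The common kernel is then the range of $G$.

Next, the range of $L_2$ is characterized by empty unused slots and by agreement of the copies of $s'$ on $\mathsf{AC}$, $\mathsf{AD}$ and $\mathsf{BC}$. We add the projectors onto violations of these conditions, represented through Eq. (10). The result is a two-body operator $K_1\ge0$ whose kernel is the range of $GL_1$.

Finally, let $F$ represent $\sqrt2-Z_f-X_f$, with $Z_f$ acting on $\mathsf{AB}$ and $X_f$ on $\mathsf{AC}$. This Hermitian operator preserves the kernel of $K_1$. There it vanishes on the flag state $\chi$ and equals $2\sqrt2$ on the orthogonal state. For a large enough constant $\kappa$, the ground space of $\kappa K_1+F$ is exactly the code, which proves (c).

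### B. Full lattice model

#### 1. Assigning terms to pairs

We associate a molecule with every point of $b\mathbb Z^d$ near the spins, where $b=128R$. Each cube of this lattice is divided into $d!$ simplices according to the ordering of the coordinates. Two molecules are *neighbors* if they share a simplex. For $d=2$, this is the triangular lattice.

Let $\lambda_u(q)$ be the barycentric coordinate of the point $q$ with respect to molecule $u$, extended by zero. At each point these functions add up to one, and at most $d+1$ of them are nonzero. On each simplex, $\lambda_u$ is affine with Lipschitz constant at most $2/b$ in the maximum norm. It therefore varies by at most $\eta=1/64$ over the support of a term.

For each term we pick a spin in its support as an anchor, and a simplex containing the anchor. The *label* of the term is the pair of vertices of this simplex with the two largest coordinates at the anchor.

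Suppose that a spin $q$ lies in two terms with disjoint labels $e$ and $e'$. For $u\in e$ and $v\notin e$, we have $\lambda_u(q)\ge\lambda_v(q)-2\eta$, and the same holds for $e'$. The molecule with the largest coordinate $\lambda_{\max}$ at $q$ lies outside one of the labels, say $e$. Both molecules of $e$ then have coordinates of at least $\lambda_{\max}-2\eta$. Comparing $e'$ with $e$ gives

$$\lambda_u(q)\ge\lambda_{\max}-4\eta\ge\tfrac14-\tfrac1{16}>0\qquad\text{for all four }u\in e\cup e'. \tag{12}$$

For $d\le2$, this is impossible.

For $d=3$, we introduce in each tetrahedron $\mathsf{ABCD}$ the coordinates

$$x_i=\sum_{u\in e_{i+}}\lambda_u-\sum_{u\in e_{i-}}\lambda_u. \tag{13}$$

Its core consists of the spins in the tetrahedron with $\max_i|x_i|\le1/4$. Equation (12) implies $|x_i|\le8\eta=1/8$, so $q$ lies in a core.

It follows that, for any spin outside the cores, the labels of its terms intersect pairwise. Pairs that intersect pairwise either share a molecule or form a triangle. In the first case we store the spin in the common molecule, and in the second we use the code of Sec. III A 2. Each core is stored in the code of Sec. III A 3. Unused qubits are set to $|0\rangle$.

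We call these codes *cells*, and their tensor product is $W$. Each molecule takes part in a bounded number of cells, and each cell contains a bounded number of spins. Hence $\nu$ depends only on $R$, with $\nu=O(R^d)$ for $d\le2$.

#### 2. Exact dynamics

There are three kinds of terms.

If $h_\ell$ meets no core, its label has access to each of its spins. The tensor product of these maps gives an operator $\tilde h_\ell$ on a single pair.

If $h_\ell$ lies inside a core, each $x_i$ varies by at most $4\eta=1/16$ over its support. Property (b) then provides $\tilde h_\ell$.

In the remaining case, $h_\ell$ meets a core without being contained in it. All four barycentric coordinates are at least $1/16$ in the core, so the support stays in the interior of the tetrahedron. It contains a spin with $\max_j|x_j|>1/4$, which gives $\max_j|x_j|>3/16$ at the anchor. The label maximizes the sum of two barycentric coordinates, and this sum equals $(1\pm x_i)/2$ for $e_{i\pm}$. The label is thus a pair $e_{i\pm}$ with $\pm x_i>3/16$ at the anchor, and hence $\pm x_i>1/8$ on the entire support. By (a), it has access to the core spins of the term. It also has access to the other spins, so $\tilde h_\ell$ again acts on a single pair.

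In all cases, $\tilde h_\ell$ is Hermitian, $\tilde h_\ell W=Wh_\ell$, and the total norm is at most $7\|h_\ell\|$. A molecule only takes part in terms anchored within distance $b$. Therefore $\tilde H=\sum_\ell\tilde h_\ell$ has strength at most $7(2b+1)^dE$ per molecule, which proves (i). Since $W$ does not depend on the couplings, these may also vary in time.

#### 3. Ground states and gap

Let $\Pi_c$ project onto the code of cell $c$. After a shift and a rescaling, the parent Hamiltonians above give two-body operators $K_c$ with $K_c\Pi_c=0$ and $K_c\ge1-\Pi_c$. For unused qubits we take $K_c=|1\rangle\langle1|$, and for directly stored spins $K_c=0$. Only finitely many cell types occur for a given $R$, so $K=\sum_cK_c$ has bounded strength.

Each $\tilde h_\ell$ is built from operators on individual cells that, together with their adjoints, preserve the code of that cell. All $\Pi_c$ therefore commute with $\tilde H$ and with $K$, and we may treat their joint eigenspaces separately. The sector with all $\Pi_c=1$ is the range of $W$, where the Hamiltonian is exactly $H$.

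Now let $m\ge1$ cells have $\Pi_c=0$, and let $n$ be the largest number of spins in a cell. The terms of $H$ that touch these cells have total norm at most $mnE$. The other terms are represented exactly in this sector, so their sum is at least $E_{\rm gs}-mnE$. The representatives of the touching terms contribute at least $-7mnE$. In this sector, we obtain

$$\tilde H+(\Delta+8nE)K\ \ge\ E_{\rm gs}-8mnE+m(\Delta+8nE)\ \ge\ E_{\rm gs}+\Delta. \tag{14}$$

This proves (ii). In particular, every gapped finite-range spin model in up to three dimensions has a two-body counterpart with the same gap and degeneracy. Their ground states are related by a circuit of constant depth.

#### 4. Digital simulation and dissipation

Initially, each spin is stored in the nearest molecule. Each cell is encoded by a bounded number of single-molecule gates and controlled phase gates between neighbors [28], and distant cells can be encoded in parallel. By Eq. (5), $W$ and its inverse are implemented exactly in a time $O(1/V_{dd})$.

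We expand the pair terms of $\tilde H$ in products $Q_uQ_v$. The bonds split into at most 14 sets of disjoint pairs, so $\tilde H$ consists of single-molecule terms and at most $14\times16^\nu$ layers of the form treated in Sec. III A 1. All coefficients are $O(E)$.

A first-order product formula with $r$ steps has error $O(NE^2t^2/r)$ [29]. Each step takes an interaction time $O(Et/(rV_{dd}))$, because the gate time is linear in the angles. The total is $O(Et/V_{dd})$ for every $r$, and choosing $r$ large enough proves (iii). A product formula of any fixed higher order changes only the constant. The number of pulses is polynomial in $N$, $Et$ and $1/\varepsilon$, so there is no conflict with the lower bound on circuit depth in Ref. [9].

The cooling steps of Ref. [4] remain available if qubits can be reset. To apply a layer of local quantum channels, we decode, apply the layer and encode again, which adds $O(1/V_{dd})$ to $T$.

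### C. The toric code in a magnetic field

The general construction makes no attempt to keep $\nu$ small. For specific models, much smaller codes exist. We place the spins on a square lattice whose faces are alternately of type $A$ and $B$, and consider

$$H=-E_0\sum_{p\in A}A_p-E_0\sum_{p\in B}B_p-\sum_r(g_xX_r+g_yY_r+g_zZ_r), \tag{15}$$

with $A_p=\prod_{r\in p}X_r$ and $B_p=\prod_{r\in p}Z_r$.

We use one molecule per spin, with three qubits $\sigma_r,\tau_r,\mu_r$, and pad a finite patch with one layer of molecules. Each face $p$ is identified with its right edge $(r,r+\hat y)$. The representatives are

$$\begin{aligned}
\tilde A_p&=\tau^x_r\tau^x_{r+\hat y},&\qquad \tilde X_r&=\sigma^x_r\mu^x_r\mu^x_{r+\hat x},\\
\tilde B_p&=\mu^z_r\mu^z_{r+\hat y},&\qquad \tilde Z_r&=\sigma^z_r\tau^z_r\tau^z_{r+\hat x},
\end{aligned} \tag{16}$$

together with $\tilde Y_r=i\tilde X_r\tilde Z_r$. Each acts on two nearest neighbors.

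To encode, we start with the spins in the qubits $\sigma$. We prepare Bell states $(|00\rangle+|11\rangle)/\sqrt2$ of the qubits $\tau$ on all $A$ edges and of the qubits $\mu$ on all $B$ edges. We then apply CNOT gates from $\tau_r$ and $\tau_{r+\hat x}$ onto $\sigma_r$, followed by CNOT gates from $\sigma_r$ onto $\mu_r$ and $\mu_{r+\hat x}$. Conjugating Eq. (16) back through these gates turns $\tilde X_r$ and $\tilde Z_r$ into $\sigma^x_r$ and $\sigma^z_r$, and gives

$$\begin{aligned}
\tilde A_p&\to A_p\;\tau^x_r\tau^x_{r+\hat y},\\
\tilde B_p&\to B_p\;\mu^z_r\mu^z_{r+\hat y}\prod_{\pm}\tau^z_{r\pm\hat x}\tau^z_{r\pm\hat x+\hat y}.
\end{aligned} \tag{17}$$

The edges on either side of a $B$ edge are $A$ edges, so all extra factors equal one on the Bell states. This establishes Eq. (3) for the model.

A time step needs two layers for the vertical bonds and two layers per field component for the horizontal bonds. Encoding and decoding take six layers of controlled gates each. With $g=|g_x|+|g_y|+|g_z|$, the interaction time at any accuracy is

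$$T=\frac{8(E_0+g)\,t}{V_{dd}}+12\,t_\pi. \tag{18}$$

For $g_y=0$, which is the $\mathbb Z_2$ gauge–Higgs model [30], even the two-state molecules of Ref. [4] suffice. The $A$ faces in every second row tile the lattice with $2\times2$ blocks. For each remaining $A$ face $p$, we add a molecule $\tau_p$ in the state $|+\rangle$ and apply CNOT gates from it to the four spins of $p$. Then $\tau^x_p$ represents $A_p$, and $Z_r\tau^z_p$ represents $Z_r$ for $r\in p$. All other terms are unchanged, because each $B$ face shares an even number of spins with $p$.

We now store the 16 basis states of each block as the position of one excitation among 16 molecules [31]. Any operator within a block becomes a two-body term, and any diagonal operator becomes a one-body term. Each $B$ face straddles only two blocks. The whole Hamiltonian is therefore two-body, and Eq. (4) holds with $\nu=1$.

### D. Imperfections

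Exact cancellation of crosstalk uses $M=O(N)$ slots per layer. In two dimensions, one may instead repeat the Hadamard rows with a spatial period $P$. This needs only $M=O(P^2)$ slots and leaves a residual coupling of $O(V_{dd}/P^3)$ per molecule, with no change in $T$.

Since $W$ is a product over cells, an error on one molecule initially affects a bounded number of spins. It can also take a cell out of its code and thereby alter nearby terms, so the scheme is not fault tolerant. The exposure to decoherence during the dipolar evolution is proportional to $T$ and does not grow as the time step is reduced. Pulse errors, in contrast, accumulate with the number of steps.

## IV. Experimental requirements

We adopt the parameters of Ref. [4] for NaK in a 532 nm lattice, where $t_\pi^{-1}\approx2$ kHz and hence $V_{dd}\approx2\pi\times1$ kHz. The rovibrational ground state of $^{23}$Na$^{40}$K has 36 nuclear spin states, of which the encoding (16) uses eight. By Eq. (18), the toric code in a field runs in real time at $E_0+g\approx2\pi\times125$ Hz, and the encoding takes about 3 ms.

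For comparison, the sequence of Ref. [4] uses eight phase gates for each of two stabilizer types on each of $z$ sublattices. A step of simulated duration $\phi/E_0$ therefore takes $16z\,t_\pi$, however small $\phi$ is. Our interaction time per step is shorter by the factor

$$\frac{2\pi z}{\phi\,(1+g/E_0)}. \tag{19}$$

This is about 160 for $z=5$, $\phi=0.1$ and $g=E_0$, and it diverges as $\phi\to0$.

These figures count dipolar time only. In this example a step needs 0.25 ms of interaction, so pulses at the 20 kHz rate quoted in Ref. [4] would dominate its duration. Approaching Eq. (18) requires considerably faster site-resolved control of several hyperfine states.

## V. Conclusion and outlook

We have shown that finite-range many-body spin interactions in up to three dimensions reduce exactly to two-body interactions, with couplings and particle dimensions that do not depend on the system size. The reduction preserves the dynamics and the low-energy spectrum of arbitrary noncommuting models. It also lets a fixed dipolar interaction simulate them with a slowdown that does not grow with size or accuracy.

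The price is the number of internal states. It is small for the toric code, but the general construction needs far more states than a molecule can offer, especially in three dimensions. We leave open whether two-state particles suffice for all models, and whether an exact reduction exists in four or more dimensions.
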